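\documentclass[a4paper]{amsart}
\usepackage[a4paper,margin=3cm]{geometry}
\usepackage{amsmath,amssymb,amsthm}
\numberwithin{equation}{section}
\newtheorem{teo}{Theorem}[section]
\newtheorem{pro}[teo]{Proposition}
\newtheorem{lem}[teo]{Lemma}
\newtheorem{cor}[teo]{Corollary}
\newtheorem{rem}[teo]{Remark}
\newcommand{\C}{\mathbb C}
\newcommand{\E}{\mathbb E}
\newcommand{\D}{\mathcal D}
\newcommand{\B}{\mathcal B}
\newcommand{\W}{\mathcal W}
\newcommand{\sD}{\mathsf D}
\newcommand{\sS}{\mathsf S}
\newcommand{\hL}{\widehat L}
\newcommand{\Hom}{\operatorname{Hom}}
\title[Brown measure and tensor products]{Convergence to the Brown measure for tensor products of random matrices}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We consider an arbitrary matrix-valued $\star$-polynomial in $X_i\otimes I$ and $I\otimes Y_j$, where the $X_i$ and $Y_j$ are independent GUE or Haar unitary matrices. We prove that its eigenvalue distribution converges to the Brown measure of the limiting operator, which lies in a tensor product of two free probability spaces. We then obtain the same conclusion for the quantum channel built from any fixed number $d\geq2$ of truncations of a Haar unitary matrix, and for Gaussian Lindblad generators with a Hamiltonian and any fixed number of jump operators. The proof uses no bound on the least singular value. It rests on a deterministic theorem about perturbations of small rank and on a dichotomy for linear pencils over the free field.
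\end{abstract}

\tableofcontents

\section{Introduction}
Let $(\mathcal A,\tau)$ be a von Neumann algebra with a faithful normal tracial state. The Fuglede--Kadison determinant and the Brown measure \cite{Brown} of $a\in\mathcal A$ are
\[
\Delta(a)=\exp\tau(\log|a|),\qquad \mu_a=\frac1{2\pi}\nabla_z^2\log\Delta(a-z).
\]
When $a$ is a matrix, $\mu_a$ is the empirical measure of its eigenvalues. So if random matrices converge to $a$ in $\star$-distribution, one expects their eigenvalues to follow $\mu_a$. This is not automatic: the moments ignore a few exponentially small singular values, and the determinant does not.

Demni and Hamdi \cite{DH} used the method of \cite{DHK} to locate the support of the Brown measure of a free unitary Brownian motion multiplied by a free projection. For large times their operator becomes that of Haagerup and Larsen \cite{HL}, which describes truncations of Haar unitary matrices. One of their motivations is random quantum channels, whose Kraus operators $U_i$ are such truncations. The channel itself, however, is the matrix $\sum_iU_i\otimes\overline{U_i}$, and the theory of one truncation does not give its eigenvalues. This paper asks whether the Brown measure still governs the eigenvalues when two tensor factors are present.

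For a single factor, the question has recently been settled in wide generality. After the quadratic case \cite{CGH}, Han \cite{Han} treated all polynomials in Ginibre matrices. Collins, Kitagawa, Miyagawa, Yuan and Zhong \cite{CKMYZ} treated all polynomials in GUE matrices, and Han \cite{Han2} extended this to other entry distributions. Brownian motions on $GL(N,\C)$ are handled in \cite{BCKP}. For two factors, the results we know concern norms \cite{BC,BoCo} or self-adjoint models \cite{LSY}. Two new obstacles appear. The matrix has size $N^2$ but only $O(N^2)$ random parameters. Moreover, its limit is not a polynomial in free variables, so the finite-dimensional Dyson equation is lost. Our main result is the following.

\begin{teo}\label{main}
Let $X_1,\dots,X_d,Y_1,\dots,Y_d$ be independent $N\times N$ matrices, each of them either a normalized GUE matrix or a Haar unitary matrix. Let $(x_i)$ and $(y_j)$ be the corresponding free families of semicircular or Haar unitary elements. Let $P$ be a $k\times k$ matrix of polynomials in $x_i\otimes1$, $1\otimes y_j$ and their adjoints, and let $P_N$ be obtained by substituting $X_i\otimes I$ and $I\otimes Y_j$. Then, for all but finitely many $z\in\C$,
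\[
\frac1{kN^2}\log|\det(P_N-z)|\longrightarrow\log\Delta(P-z)\quad\text{in probability}.
\]
Consequently $\mu_{P_N}\to\mu_P$ weakly in probability.
\end{teo}

There is no assumption on $P$. Ginibre matrices and their adjoints are included, and so is every matrix over the group algebra of a product of two free groups.

Our second result concerns the random channels of \cite{BCSZ,SRCP} and the random Lindblad generators of \cite{DLTCZ,SRP}, in which the two factors are not independent. We keep the number $d$ of operators fixed. The circular law conjectured in \cite{BCSZ,LSY} belongs to the different regime $d\to\infty$.

\begin{teo}\label{open}
Each of the following operators on $M_N(\C)$ has an empirical eigenvalue distribution which converges weakly in probability to the stated Brown measure.
\begin{enumerate}
\item Let $d\geq2$, and let $U_1,\dots,U_d$ be the $N\times N$ blocks of the first block column of a Haar unitary matrix of size $dN$, with limit $(u_i)$ in $\star$-distribution. For the channel $\xi\mapsto\sum_iU_i\xi U_i^\star$, the limit is the Brown measure of $\sum_iu_i\otimes u_i$.
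\item Let $d\geq1$ and $\alpha\in\mathbb R\setminus\{0\}$. Let $H$ be a GUE matrix and $G_1,\dots,G_d$ Ginibre matrices, all independent, with limit $(s,c_1,\dots,c_d)$. For the generator
\[
\xi\mapsto-\mathrm i\alpha[H,\xi]+\sum_i\Big(G_i\xi G_i^\star-\tfrac12G_i^\star G_i\xi-\tfrac12\xi G_i^\star G_i\Big),
\]
the limit is the Brown measure of $\sum_ic_i\otimes c_i+a\otimes1+1\otimes a$, where $a=-\mathrm i\alpha s-\frac12\sum_ic_i^\star c_i$.
\end{enumerate}
\end{teo}

The proof begins with a matrix version of Mahler's inequality for polynomials. It shows that, on the exponential scale, a typical determinant is as large as any determinant obtained by changing the $X_i$ and $Y_j$ by matrices of small rank. It then remains to find one such change which reaches the Fuglede--Kadison determinant. To do so, we view $P-z$ as a pencil in $x$ with coefficients in the free field of $y$, and we factor it. If the coefficients of an irreducible factor satisfy a polynomial identity, its determinant splits along the spectrum of a single element. If they do not, we can add to it arbitrary Kronecker products of small rank, and four such products suffice.

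Regularization by small perturbations goes back to \'Sniady \cite{Sni}. Linearization is also the starting point of \cite{CGH,Han,CKMYZ}, and the factorization of pencils is studied in \cite{Cohn,HKV}. The complex rotation in Lemma \ref{typical} is taken from \cite{CKMYZ}.

Section 2 states the deterministic result, Theorem \ref{det}, and reduces it to irreducible pencils. Section 3 contains the algebraic dichotomy, and Section 4 proves Theorem \ref{det}. Theorems \ref{main} and \ref{open} are deduced in Section 5.

\section{Determinants under perturbations of small rank}
\subsection{An inequality of Mahler type}
A polynomial in the entries of one or several matrices has \emph{rank degree} at most $D$ if it has degree at most $D$ in $t$ whenever one of the matrices moves on a line $A+tuv^\star$.

\begin{lem}\label{mahler}
Let $h$ have rank degree at most $D$ on $M_N(\C)$, and let $1\le r\le N$ and $R\geq1$. Let $W$ be a Haar $N\times r$ isometry. Let $G$ be independent of $W$, and either a Haar $N\times r$ isometry or an $N\times r$ matrix of independent complex Gaussians of variance $1/N$. For every $E$ of rank at most $r$ and norm at most $R$,
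\[
\log|h(E)|\le\E\log|h(GW^\star)|+CDr\log(eRN/r).
\]
\end{lem}
\begin{proof}
Write $E=AB^\star$ and treat the two factors in turn. It suffices to compare $\log|h(A)|$ with $\E\log|h(G)|$ when $h$ is defined on $N\times r$ matrices and $\|A\|\le R$. By the maximum principle, applied to each singular value, we may assume that $A=RA_0$ with $A_0$ an isometry. Let $V$ be Haar in $U(r)$. Jensen's formula shows that
\begin{equation}\label{jensen}
\E\log|h(AVg)|\ \text{ is nondecreasing and $D$-Lipschitz in each }\log s_j(g),
\end{equation}
where the $s_j$ are the singular values and the singular vectors are kept fixed.

Write $V=V'\operatorname{diag}(w)V'^\star$, with $V'$ Haar and independent of the randomly ordered eigenvalues. Given $w_1,\dots,w_{j-1}$, the density of $w_j$ for normalized arc length is at most $r/(r-j+1)$ \cite{HKPV}. For a probability density $\nu\le m$ on the circle and $a\in\C$, we have
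\[
\int\log|w-a|\,d\nu(w)\geq\log|1-a|-2\log(Cm).
\]
This is clear for $|a|\geq2$, and follows from $\int|w-a|^{-1/2}d\nu\le Cm$ otherwise. Starting from $w=(1,\dots,1)$, we randomize one coordinate at a time. Since $r^r/r!\le e^r$, this gives $\log|h(A)|\le\E\log|h(AV)|+CDr$.

The component of $G$ orthogonal to the range of $A$ has a uniform phase. Hence $\E\log|h(G)|\geq\E\log|h(Ag)|$ with $g=A_0^\star G/R$, and the law of $g$ is left invariant. We conclude by \eqref{jensen} and
\begin{equation}\label{minor}
\E\sum_j\log^+\frac1{s_j(A_0^\star G)}\le Cr\log(eN/r).
\end{equation}
For Gaussian $G$, \eqref{minor} follows from $\E\log|\det A_0^\star G|^2\geq-r\log(N/r)-Cr$ and $\E\sum s_j^2\le r$. The Haar isometry is $G(G^\star G)^{-1/2}$, and $\E\log\det G^\star G\le0$.
\end{proof}

For a polynomial in several matrices, the lemma is applied to each of them in turn.

\subsection{Notation}
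A \emph{point} of size $n$ is a $d$-tuple of complex $n\times n$ matrices. Let $\D$ be the free field in $y=(y_1,\dots,y_d)$. We use the following facts, for $x$ as well as for $y$ \cite{Ami,Cohn,KVV}.
\begin{itemize}
\item Finitely many elements of $\D$ are entries of a matrix $\mathsf uK(y)^{-1}\mathsf v$, with $\mathsf u,\mathsf v$ constant and $K$ an affine pencil. They are defined at the points where $K$ is invertible, and the identities of $\D$ hold there.
\item A square matrix over $\D$ is invertible if and only if it is defined and invertible at some point.
\item A pencil which is invertible at some point is invertible at some point of every large size \cite{DM}.
\item A square polynomial matrix, enlarged by an identity block, becomes an affine pencil after multiplication on both sides by unipotent triangular polynomial matrices. This is called linearization.
\end{itemize}

Let $X=(X_N)$ and $Y=(Y_N)$ be bounded sequences of points of size $N$. Limits in $N$ are taken along a fixed free ultrafilter, and ``bounded'' means uniformly in $N$. For a square matrix $L$ over $\C\langle x\rangle\otimes\C\langle y\rangle$, let $L(X,Y)$ be its value at $X_i\otimes I$ and $I\otimes Y_j$. We call the two tensor factors the first and the second \emph{leg}. Set
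\[
\sD(L(X,Y))=\lim_{\eta\downarrow0}\lim_N\frac1{2N^2}\log\det\big(|L(X,Y)|^2+\eta^2\big).
\]
For a polynomial in one leg, define $\sD_1$ in the same way with $N$ in place of $N^2$. We keep these normalizations for sequences of size $O(N)$.

Up to a dimension factor, $\sD_1$ and $\sD$ are the logarithms of Fuglede--Kadison determinants in the tracial ultraproduct and in its tensor square. They are thus additive on products and on block triangular matrices, upper semicontinuous, and subharmonic along holomorphic families \cite{Brown,HS1}. For a matrix with bounded inverse, they equal the limit of the normalized $\log|\det|$.

After discarding fewer than $n$ rows and columns, we may view each matrix as an $n\times n$ array of \emph{blocks}. The pair $(X,Y)$ is \emph{admissible} if $\sD>-\infty$ for every square matrix polynomial in the blocks, for any $n$, which is invertible at some pair of points. Until the end of Section 4, $(X,Y)$ is an admissible pair.

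Finally, a \emph{$\delta$-modification} of $X$ is a bounded sequence $X'$ of size $N+m$, with $0<\lim m/N\le\delta$, such that each $X_i'-X_i\oplus0$ has rank at most $\delta N$.

\subsection{The case of one leg}
\begin{lem}\label{words}
Let $K=1-\sum_jy_j\otimes\alpha_j$ and $T=\sum_wE_w\otimes w(\alpha)$, where $w$ runs over a fixed finite set of nonempty words and the $E_w$ have rank at most $r$. One can add $O(r)$ coordinates to a point $Y$, and perturb $Y\oplus0$ by matrices of rank $O(r)$, so that the block of $K$ on the new coordinates is unipotent with Schur complement $K(Y)-T$. The construction does not depend on $\alpha$.
\end{lem}
\begin{proof}
For $w=j_1\cdots j_p$, write $E_w=BC$ with $C$ a coisometry. If $p=1$, add $E_w$ to $Y_{j_1}$. Otherwise add a \emph{chain} of $p-1$ copies of $\C^r$. Let $y_{j_p}$ map the old space to the first copy by $C$, let $y_{j_{p-1}}$ map the first copy identically to the second, and so on. Let $y_{j_1}$ map the last copy to the old space by $B$.
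\end{proof}

\begin{lem}\label{reg}
Let $Y^0$ be a point of size $n$, and let $K$ be a square matrix polynomial in the $n\times n$ blocks of $y$ which is invertible at $Y^0$. Let $Y$ be any bounded sequence with $\sD_1(K(Y))>-\infty$. Let $\theta>0$ and $m/N\to\delta>0$. There is a sequence $Y'(w)$, affine in $w\in\C$, such that:
\begin{enumerate}
\item for $|w|\le1$, $Y'(w)-Y\oplus(Y^0\otimes I_m)$ has norm at most $\theta$ and rank at most $3nm$;
\item $Y'(0)$ is block triangular, and its diagonal blocks are $Y$ and copies of $Y^0$;
\item $K(Y'(w))^{-1}$ is bounded, uniformly for $|w|=1$.
\end{enumerate}
\end{lem}
\begin{proof}
Take the blocks of $y-Y^0\otimes I$ as variables and linearize. We may then assume that $Y^0=0$ and $K=1-\sum y_j\otimes\alpha_j$. Put $\alpha$ in block triangular form with irreducible diagonal blocks. It suffices to bound the inverses of the diagonal blocks of $K$.

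Let $\alpha^{(t)}$ run over the nonzero diagonal blocks up to similarity, and let $K_t$ be the corresponding pencils. Each $\sD_1(K_t(Y))$ is finite, so the proportion of singular values of $K_t(Y)$ below $\eta$ tends to $0$ with $\eta$. Let $E_t$ be the unitary polar part of $K_t(Y)$, restricted to the corresponding singular vectors. For $|w|=1$, all singular values of $K_t(Y)-2\eta wE_t$ are at least $\eta$.

By the density theorem for the inequivalent simple modules $\alpha^{(t)}$, a single sum $T$ as in Lemma \ref{words} equals $2\eta wE_t$ on every $\alpha^{(t)}$. Apply that lemma, placing $w$ in the factors $B$. Multiply the other links of each chain by a small constant, and compensate in $B$. For small $\eta$ we obtain (1), with the unused new coordinates left at $0$.
\end{proof}

The lemma applies to finitely many $K$ at once. Through their pencils, it also applies to rational matrices which are defined and invertible at $Y^0$. By subharmonicity, we may choose $w$ with $|w|=1$ so that a given positive combination of quantities $\sD$ or $\sD_1$ is at least its value at $w=0$. By (2), that value is the sum of the contributions of the diagonal blocks. Adding one more point of bounded size to adjust the dimension, we get the following.

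\begin{cor}\label{oneleg}
Let $K$ be a polynomial matrix which is invertible over $\D$, and let $m/N\to\delta\in(0,1)$. There is a $4\delta$-modification $Y'$ of size $N+m$ such that $K(Y')^{-1}$ is bounded and $\lim N^{-1}\log|\det K(Y')|\geq\sD_1(K(Y))-C\delta$. Neither $C$ nor the bound on $\|Y'\|$ depends on $\delta$. The same holds on the first leg.
\end{cor}

\subsection{The deterministic theorem}
Let $\mathcal L$ be the set of square polynomial matrices $L$ such that $L(0,y)$ is invertible over $\D$. By linearization, $\det L$ has rank degree $O(N)$. For small $\delta$ and $m/N\to\delta$, set $X_i^\delta=X_i\oplus0_m+W_iW_i'^\star$, where $W_i,W_i'$ are independent Haar isometries with $4m$ columns. Define $Y^\delta$ likewise, independently, and set
\[
\sS_\delta(L)=\lim_NN^{-2}\,\E\log|\det L(X^\delta,Y^\delta)|.
\]

\begin{lem}\label{pad}
If $L\in\mathcal L$ and $X',Y'$ are $\delta/10$-modifications of norm at most $R$, then
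\[
\sS_\delta(L)\geq\lim_NN^{-2}\log|\det L(X',Y')|-C\delta\log(1/\delta).
\]
Here $C$ depends only on $L$, $R$, and the norms and limiting $\star$-distributions of $X$ and $Y$.
\end{lem}
\begin{proof}
Add an independent $WW'^\star$ of rank $m$ to each matrix of $X'$ and $Y'$, and call the results $X''$ and $Y''$. By subharmonicity, the mean of $\log|\det L|$ does not decrease. Let $Y^0$ be a fixed point with $L(0,Y^0)$ invertible. Corollary \ref{oneleg} and Lemma \ref{mahler} show that the means of $\log|\det L(X'',Y^0)|$ and $\log|\det L(0,Y'')|$ are at least $-CN$.

Complete $X''$ to size $N+m$ by a zero block, and $Y''$ by a direct sum of such points $Y^0$ from a fixed finite list. The three new diagonal blocks of $L$ contribute at least $-C\delta N^2$ in mean. The completed tuples differ from $X\oplus0$ and $Y\oplus0$ by rank at most $4m$, so Lemma \ref{mahler} applies.
\end{proof}

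Applying the lemma to realizations of $(X^{\delta'},Y^{\delta'})$ with $\delta'\le\delta/100$, we see that $\sS(L)=\lim_{\delta\to0}\sS_\delta(L)$ exists and that
\begin{equation}\label{Sdelta}
\sS_\delta(L)\geq\sS(L)-C\delta\log(1/\delta).
\end{equation}
Write $\sD(L)$ for $\sD(L(X,Y))$. A $\delta$-modification changes $L$ by rank $O(\delta N^2)$, so interlacing gives $\sS(L)\le\sD(L)$.

\begin{teo}\label{det}
For every admissible pair and every $L\in\mathcal L$, we have $\sS(L)=\sD(L)$.
\end{teo}

By Corollary \ref{oneleg} and Lemma \ref{mahler}, this holds when $L$ depends on one leg only.

Now let $L$ have entries in $\C\langle x\rangle\otimes\D$, with $L(0,y)$ invertible. It is the Schur complement of a block $K(y)$ in some $\hL\in\mathcal L$, which we call a \emph{dilation} of $L$. Set $\sS(L)=\sS(\hL)-\sS(K)$ and $\sD(L)=\sD(\hL)-\sD(K)$. Both are independent of the dilation, and additive on products and block triangular matrices. For $\sS$, this is because it is still a limit of mean log-determinants. For $\sD$, admissibility embeds $\D$ in the algebra of affiliated operators with integrable $\log^+$, where $\Delta$ has these properties \cite{HS1}. Moreover $\sD(L)$ is finite and $\sS(L)\le\sD(L)$.

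Linearize $L$, multiply by $L(0,y)^{-1}$, and pass to a block triangular form over $\D$. This reduces Theorem \ref{det} to
\begin{equation}\label{pencil}
L=1-\sum_ix_i\otimes a_i,\qquad a_i\in M_k(\D),
\end{equation}
where $a$ is \emph{irreducible}: no proper nonzero subspace of the right $\D$-space $\D^k$ is invariant under all the $a_i$.

\section{Irreducible pencils over the free field}
Let $a$ be irreducible and let $\B$ be the unital $\C$-algebra it generates. Only points in the domain of $a$ are considered, and \emph{generic} refers to the Zariski topology in a given size. A point $Y$ of size $n$ makes $V(Y)=\C^k\otimes\C^n$ a $\B$-module. We say that $\B$ is \emph{PI} if it satisfies a polynomial identity.

\subsection{Ideals and mobile elements}
\begin{lem}\label{ideal}
Every nonzero ideal $\mathcal I$ of $\B$ contains an element which is invertible in $M_k(\D)$. In particular $\B$ is prime.
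\end{lem}
\begin{proof}
Let $\gamma\in\mathcal I$ have maximal rank, and suppose that $\gamma v=0$ and $\zeta\gamma=0$ with $v,\zeta\neq0$. The common kernel of $\mathcal I$ and the subspace $\mathcal Iv\D$ are invariant, so $\zeta\gamma'v\neq0$ for some $\gamma'\in\mathcal I$. Border a maximal invertible submatrix of $\gamma$ by $\zeta$ and $v$, replace $\gamma$ by $\gamma+t\gamma'$, and divide the last row by $t$. The result is affine in $t$ and invertible at $t=0$, hence invertible for all but finitely many $t\in\C$. This contradicts maximality.
\end{proof}

Call $\beta\in M_k(\D)$ \emph{mobile} if it has disjoint spectra at two points.

\begin{lem}\label{mobile}
\begin{enumerate}
\item If $\beta$ is mobile, there are $n_0,m_0$ with the following property. In every size divisible by $n_0$, $\beta$ has disjoint spectra at a generic pair of points, and its eigenvalues at a generic point have multiplicity at most $m_0$.
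\item If $\dim\B<\infty$, then $a$ is similar to a tuple of complex matrices. Otherwise $\B$ contains a mobile element, which may be taken without constant term.
\item The commutant of $\B$ in $M_k(\D)$ is a division algebra whose nonscalar elements are mobile.
\item Suppose that, in every size divisible by some $n_0$, the generic $V(Y)$ has a composition factor of dimension at most $m_1$, with $m_1$ fixed. Then $\B$ is PI.
\end{enumerate}
\end{lem}
\begin{proof}
(1) Taking multiples, the two points have the same size $n_0$. A generic point of that size then avoids any given finite set of eigenvalues. Direct sums give the claim with $m_0=kn_0$.

(2) A finite-dimensional prime algebra is a matrix algebra, and we use a basis adapted to its matrix units. If $\dim\B=\infty$, the annihilator of $V(Y)$ contains an invertible element. This element is zero at $Y$ and invertible at another point.

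(3) The first claim is Schur's lemma. If $\beta$ is nonscalar and $\chi$ is the characteristic polynomial of $\beta(Y)$, then $\chi(\beta)$ is invertible, hence invertible at some point.

(4) By the Amitsur--Levitzki theorem, these factors are annihilated by the ideal generated by the values of the standard polynomial of degree $2m_1$. This ideal contains no invertible element, so it is zero.
\end{proof}

\subsection{The PI case}
\begin{pro}\label{PI}
If $\B$ is PI and infinite-dimensional, it has a mobile central element $\beta$ such that $\C(\beta)\B$ is finite-dimensional over $\C(\beta)$.
\end{pro}
\begin{proof}
By the Posner--Rowen theorem \cite{Row}, $\mathcal Z\B$ is finite-dimensional over the fraction field $\mathcal Z$ of the center of $\B$. Hence there is a nonscalar central $\beta$. Only finitely many structure constants are involved, so it suffices to show that every $\beta'\in\mathcal Z$ is algebraic over $\C(\beta)$. Suppose it is not, and write $\beta,\beta'$ with a common pencil $K$ of size $k'$.

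Consider a line $Y_j+tc_juv^\star$. Let $\Gamma\subset\C^2$ be the curve traced by the nonconstant branches of the joint eigenvalues of $(\beta,\beta')$. On this line, $\det K\cdot\det(s\beta+s'\beta'-s'')$ has degree at most $k'$ in $t$. A generic affine line of $\C^2$ meets $\Gamma$ at points coming from distinct values of $t$. Therefore $\deg\Gamma\le k'$.

On the other hand, every nonzero polynomial in $(\beta,\beta')$ is invertible. So we can choose successively generic points $Y^1,\dots,Y^p$, with disjoint spectra, and joint eigenvalues $z_1,\dots,z_p$ at these points which lie on no curve of degree at most $k'$. By Lemma \ref{mobile}(1), we may assume that each $z_l$ has nonzero differential as a function of $Y^l$. The multiplicity of $z_l$ therefore drops along some line of the above form through $Y=\bigoplus Y^l$. This condition on the line is Zariski open, so one line works for all $l$. Then all the $z_l$ lie on $\Gamma$, a contradiction.
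\end{proof}

\subsection{The non-PI case}
Fix a mobile $\beta\in\B$ without constant term. Let $Y,Y^0$ be points where $\beta$ has disjoint spectra, and let $\chi$ be the characteristic polynomial of $\beta(Y^0)$. At the point $\left(\begin{smallmatrix}Y&b\\0&Y^0\end{smallmatrix}\right)$, an element $\sigma\in\B$ has an off-diagonal block $\partial_b\sigma$ which is linear in $b$. The spectral idempotent of $\beta$ for the spectrum of $\beta(Y^0)$ is
\[
e=\begin{pmatrix}0&-\chi(\beta(Y))^{-1}\partial_b\chi(\beta)\\0&1\end{pmatrix}.
\]
For $\sigma,\sigma'\in\B$, put
\begin{equation}\label{gamma}
\gamma=\beta\chi(\beta)\sigma,\qquad\gamma'=\sigma'\chi(\beta)\beta.
\end{equation}
Both vanish at $Y^0$. Let $\rho_b$ be the off-diagonal block of $\gamma e$. Let $\rho'_c$ be the off-diagonal block of $e\gamma'$ at the point $\left(\begin{smallmatrix}Y&0\\c&Y^0\end{smallmatrix}\right)$, with the corresponding idempotent.

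Suppose that the tuple $b$ has a single nonzero column $\mathsf b$, and $c$ a single nonzero row $\mathsf c$. Summing over a basis of $V(Y^0)$, we get
\begin{equation}\label{Psi}
\rho_b\rho_c'=\Psi(\mathsf b\mathsf c),\qquad\Psi(E)=\sum_v\rho_v(Y)\,E\,\rho_v'(Y),
\end{equation}
where the columns $\rho_v$ and the rows $\rho_v'$ have entries in $\D$. The same formula holds with $Y^0\otimes I_r$ in place of $Y^0$, when $\mathsf b$ has $r$ columns and $\mathsf c$ has $r$ rows. Let $e_{ij}$ denote the matrix units of $M_k(\C)$.

\begin{pro}\label{wild}
Suppose that $\B$ is not PI. One can choose a generic $Y^0$ of size divisible by $n_0$, the elements $\sigma,\sigma'$, and the positions of $\mathsf b,\mathsf c$ so that each map $E\mapsto e_{ij}\otimes E$ is a finite sum of maps
\[
E\mapsto\sigma_l\Psi(\phi_lE\phi_l')\sigma_l',\qquad\sigma_l,\sigma_l'\in\B,\quad\phi_l,\phi_l'\in\D.
\]
\end{pro}
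\begin{proof}
The commutant of $\B$ is $\C$. Otherwise the generalized eigenspaces of a mobile element of the commutant would be submodules of bounded dimension, contrary to Lemma \ref{mobile}(4). By Jacobson's density theorem, the maps $\rho\mapsto\sum\sigma_l\rho\phi_l$ can send finitely many $\C$-independent vectors of $\D^k$ to arbitrary targets. The same holds for rows. It is therefore enough to make the tensor $\sum\rho_v\otimes\rho_v'$ nonzero.

Let $\W(Y^0)$ be the set of $v\in V(Y^0)$ such that $(1-e)\sigma ev=0$ for all $\sigma$, all $b$, and all $Y$ of the same size $n$ with disjoint spectrum. It is a submodule, and it depends rationally on a generic $Y^0$.

Suppose first that $\W(Y^0)=0$ generically, for some $n$ divisible by $n_0$. Exchanging the roles of two generic points shows that some $\rho_c'$ is nonzero. A nonzero vector in its range is not in $\W(Y^0)$, so some $\rho_b$ does not annihilate it. The tensor is then nonzero, as required.

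Suppose now that $\W=\W(Y^0)$ has generic dimension $w>0$ for every such $n$. Write $V=V(Y^0)$, and let $\nu$ be the number of distinct composition factors of $\W$. Let $\chi_\W$ be the characteristic polynomial of $\beta$ on $\W$. We estimate the generic rank of the map $Y^0\mapsto\chi_\W$ in two ways.

For $\xi\in\Hom_\C(\W,V(Y))$, consider the linear map
\[
\Theta(\xi,b)=\big(\partial_ba_i+a_i(Y)\xi-\xi a_i(Y^0)\big)_i\big|_\W .
\]
For generic $Y$, the space $e\W$ is a submodule, so the range of $\Theta$ is attained with $b=0$. The rank of $\Theta$ is thus at most $wkn$, and this remains true at $Y=Y^0$. There, the restriction to $b=0$ has rank $wkn-\dim\Hom_\B(\W,V)$. So the directions $b$ for which $\Theta(\xi,b)=0$ is solvable have codimension at most $\dim\Hom_\B(\W,V)$.

Take such a solution. Let $\iota$ be the inclusion of $\W$ in $V$, and $a_\W$ the action of $a$ on $\W$. Differentiating $a\iota=\iota a_\W$ in the direction $b$ gives
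\[
a(\dot\iota-\xi)-(\dot\iota-\xi)a_\W=\iota\dot a_\W .
\]
Hence $\dot\iota-\xi$ induces a module map $\W\to V/\W$, which is linear in $(\xi,b)$. When this map vanishes, $\dot a_\W$ is a commutator and $\dot\chi_\W=0$. All composition factors of $V$ have multiplicity at most $m_0$. Therefore the rank is at most
\[
\dim\Hom_\B(\W,V)+\dim\Hom_\B(\W,V/\W)\le2m_0^2\nu .
\]

For the other estimate, $\chi_\W$ is a monic divisor of $\chi$ with rational coefficients. By Gauss's lemma it extends regularly to all points of the domain. Restrict it to direct sums of generic points of size $n_0$. Its roots involve at least $w/m_0$ summands, and each root is a nonconstant function of its own summand. So the rank is at least $w/m_0$.

It follows that $\nu\geq w/(2m_0^3)$, so $\W$ has a composition factor of dimension at most $2m_0^3$. This contradicts Lemma \ref{mobile}(4).
\end{proof}

\section{Proof of Theorem \ref{det}}
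Let $L$ be as in \eqref{pencil}. By Lemma \ref{pad}, it suffices to find $\delta$-modifications, with $\delta$ arbitrarily small and norms bounded independently of $\delta$, at which the normalized log-determinant of a dilation is almost its $\sD$.

\subsection{The PI case}
If $\dim\B<\infty$, then $L$ is similar to a pencil in $x$ alone and we are done. Otherwise take $\beta$ from Proposition \ref{PI} and a basis $(e_t)$ of $\C(\beta)\B$. In this basis, left multiplication by $a_i$ has a matrix $\tilde a_i(\beta)/\pi(\beta)$, with $\tilde a_i$ and $\pi$ polynomial. The surjection $(v_t)\mapsto\sum e_tv_t$ onto $\D^k$ intertwines this matrix with $a_i$. So $L$ is a diagonal block in a triangular form of $\pi(\beta)^{-1}A(x,\beta)$, where
\[
A(x,z)=\pi(z)-\sum_ix_i\otimes\tilde a_i(z).
\]
Since $\sS\le\sD$ for every block, it is enough to prove $\sS\geq\sD$ for a dilation $\widehat A$ of $A(x,\beta)$. Call its denominator $K$.

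Fix $\varepsilon>0$. Lemma \ref{reg} gives a modification $Y'$, with a fixed base point $Y^0$ and an arbitrarily small parameter, such that $K^{-1}$, $\beta$ and $\pi(\beta)^{-1}$ are bounded at $Y'$ and $\sD(\widehat A(X,Y'))\geq\sD(\widehat A)-\varepsilon$. Let $\mu$ be the Brown measure of $\beta(Y')$ in the ultraproduct, scaled as $\sD_1$ is. Put $\phi(z)=\sD_1(A(X,z))$. We claim that
\begin{equation}\label{schultz}
\sD\big(A(X,\beta(Y'))\big)\le\int\phi\,d\mu .
\end{equation}
Linearizing in $z$, we may replace $A(X,z)$ by $A_0+zA_1$. If $A_0$ is invertible, equality holds. Indeed, the Brown measure of a tensor product is the image of the product of the Brown measures under multiplication \cite{HS2,Sch}. In general, write $A_0=u|A_0|$ with $u$ unitary, and replace $A_0$ by $A_0+\eta wu$. This is invertible for almost every $w$ on the unit circle. Average over $w$, use subharmonicity on the left, and let $\eta\to0$ using upper semicontinuity on the right.

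Choose $\theta>0$ so small that the three bounds persist, up to a factor $2$, within distance $\theta$ of $Y'\oplus(Y^0\otimes I)$. The eigenvalues of $\beta$ then stay in a compact set $\mathcal K$ on which $\pi\neq0$.

On the first leg, take $\delta_1$ small. For $z_0\in\mathcal K$, Corollary \ref{oneleg} provides a modification at which $A(\cdot,z_0)$ has bounded inverse and normalized log-determinant at least $\phi(z_0)-C\delta_1$. The constant $C$ is uniform on $\mathcal K$. Because the inverse is bounded, almost the same estimate holds for $z$ near $z_0$. Now use a finite cover of $\mathcal K$, the upper semicontinuity of $\phi$, and Lemma \ref{mahler}. We obtain a lower semicontinuous function $h\geq\phi-\varepsilon$ such that
\begin{equation}\label{hlsc}
N^{-1}\E\log|\det A(X^{\delta_1},z)|\geq h(z)\qquad(z\in\mathcal K).
\end{equation}

On the second leg, let $Y''=Y'\oplus(Y^0\otimes I_m)+\theta WW'^\star$, with rank $3nm$ and $m/N\to\delta'$. Apply Lemmas \ref{reg} and \ref{mahler} to a dilation of $\beta-z$. For almost every $z$, they show that the limit of $N^{-1}\E\log|\det(\beta(Y'')-z)|$ is at least $\sD_1(\beta(Y')-z)-o(1)$ as $\delta'\to0$. Interlacing gives the opposite bound. So the mean eigenvalue measure of $\beta(Y'')$ tends to $\mu$ as $\delta'\to0$.

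Finally, $\det A(X^{\delta_1},\beta(Y''))$ is the product of the $\det A(X^{\delta_1},z)$ over the eigenvalues $z$ of $\beta(Y'')$. By \eqref{schultz} and \eqref{hlsc}, for small $\delta_1$ and $\delta'$,
\[
\lim_NN^{-2}\,\E\log|\det\widehat A(X^{\delta_1},Y'')|\geq\sD(\widehat A)-C\varepsilon .
\]
This settles the PI case.

\subsection{Two lemmas on Young diagrams}
Index the basis of $\C^p\otimes\C^q$ by a grid with $p$ rows and $q$ columns. For subsets $\lambda,\lambda'$ of the grid of equal size, let $A_{\lambda',\lambda}$ be the corresponding minor of an operator $A$.

\begin{lem}\label{howe}
For every $A$ and $j\le pq$, there are $g,g'\in U(p)\otimes U(q)$ and Young diagrams $\lambda,\lambda'$ with $j$ boxes such that
$|(gAg')_{\lambda',\lambda}|\geq\binom{pq}j^{-1}\|\Lambda^jA\|$.
\end{lem}
\begin{proof}
By skew Howe duality \cite{Howe}, $\Lambda^j(\C^p\otimes\C^q)$ is the orthogonal sum of the irreducible representations generated by the coordinate vectors $e_\lambda$, one for each diagram. Schur orthogonality shows that every unit vector $\Omega$ satisfies $|\langle ge_\lambda,\Omega\rangle|^2\geq\binom{pq}j^{-1}$ for some $g$ and $\lambda$. Apply this on each side.
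\end{proof}

\begin{lem}\label{four}
For every operator $Z$ on $\C^p\otimes\C^q$, there are $g,g'\in U(p)\otimes U(q)$, $g''\in U(2p)\otimes U(q)$ and $G\in U(3p)$ such that
\[
\big|\det\big(1+(gZg'\oplus g'')(G\otimes1)\big)\big|\geq e^{-Cpq}\max_j\|\Lambda^jZ\| .
\]
\end{lem}
\begin{proof}
Take $g,g',\lambda,\lambda'$ from Lemma \ref{howe} for the best $j$. Let $\lambda_l$ and $\lambda_l'$ be the column heights. Reorder the columns greedily, so that the partial sums of $\lambda_l'-\lambda_l$ stay in $[-p,p]$. Set $\nu_1=p$ and $\nu_{l+1}=\nu_l+\lambda_l'-\lambda_l$, with indices modulo $q$. Let $\nu$ be the subset of the $2p\times q$ grid whose column $l$ is the initial segment of length $\nu_l$. A set whose columns are initial segments is the only set with its row and column sums.

Let $S$ be the cyclic shift $e_l\mapsto e_{l+1}$. Replace $g$, $g'$ and $g''$ by $tg$, $g't'$ and $t''(1\otimes S)$, where $t,t',t''$ run over the diagonal tori. Expand the determinant by the Cauchy--Binet formula, and take the Fourier coefficient given by the row and column sums of $\lambda'$, $\lambda$ and $\nu$. Exactly one term remains. It is $\pm(gZg')_{\lambda',\lambda}$ times a product of $q$ minors of $G$, the $l$-th of which has $\lambda_l+\nu_{l+1}$ rows and $\lambda_l'+\nu_l$ columns. These two numbers are equal. By \eqref{minor}, the product is at least $e^{-Cpq}$ in modulus for some $G$. The supremum of a function dominates its Fourier coefficients.
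\end{proof}

\subsection{Observing one leg from the other}
Lemma \ref{howe} will locate the large part of a resolvent on subspaces which have small rank on one leg. The next lemma transfers this part to a subspace which has small rank on both legs.

\begin{lem}\label{observe}
Let $\hL$ be an affine pencil in $(x,y)$, and let $Y^1$ be a point such that $\hL(x,Y^1)$ is invertible over the free field of $x$. There is a polynomial matrix $K'$ in the blocks of $y$, invertible at $Y^1$, with the following property.

Let $\delta>0$, and let $X^1$ be a generic point of sufficiently large and divisible size. There is a polynomial matrix $K''$ in the blocks of $x$, invertible at $X^1$, such that the following holds for all bounded sequences $X',Y'$ of size at most $2N$ with $K''(X')^{-1}$ and $K'(Y')^{-1}$ bounded.

For $\theta>0$ there is a constant $J$ such that every projection $Q_2$ on the second leg has an associated projection $Q$ on the first leg, of rank at most $\delta N$, and an associated block triangular point $\widetilde Y$. This point lies within $\theta$ of $Y'\oplus(Y^1\otimes I)$, has diagonal blocks $Y'$ and copies of $Y^1$, has at most $J\operatorname{rank}Q_2$ new coordinates, and
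\[
\|(1\otimes Q_2)\xi\|\le J\|(Q\otimes1)\xi^+\|+J\|\hL(X',Y')\xi\|\qquad\text{for all }\xi .
\]
Here $\xi^+$ is the vector on the new coordinates for which the new coordinates of $\hL(X',\widetilde Y)(\xi,\xi^+)$ vanish.
\end{lem}
\begin{proof}
Take the blocks of $y-Y^1\otimes I$ as variables, and multiply by $\hL(x,Y^1)^{-1}$. The pencil becomes $1-\sum_ja_j'\otimes y_j$, with $a_j'$ over the free field of $x$. Put $a'$ in block upper triangular form with irreducible diagonal blocks, and write $\xi=(\xi_t)$ accordingly. By Lemma \ref{mobile}(2), each diagonal block is either constant or has a mobile element $\beta_t$ without constant term. Let $K'$ be the direct sum of the pencils $K_t(y)$ of the constant blocks.

Let $X^1$ have size $n$. For the other blocks, $\beta_t(X^1)$ is invertible and its eigenvalues have multiplicity at most $m_0$. So there is a matrix $c_t$ with $m_0$ rows such that the rows of the $c_t\beta_t(X^1)^s$, $s\geq1$, span the whole space. Select a basis among these rows. It defines a square rational matrix in the blocks of $x$ which is invertible at $X^1$. Choose $K''$ so that this matrix, the $a_j'$, and the changes of basis above are bounded at $X'$, together with the inverses that we use. Then
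\begin{equation}\label{krylov}
\|\xi_t\|\le C\sum_s\|(c_t\otimes I)\beta_t(X')^s\xi_t\|,
\end{equation}
where the sum is finite. Let $Q$ be the projection onto the support, in the first leg, of the functionals $\xi\mapsto(c_t\otimes I)\xi_t$. Its rank is $O(N/n)$, which is at most $\delta N$ for large $n$.

Let $c$ be a bounded map of rank $r$ on the second leg, and $w$ a nonempty word. Attach a chain as in Lemma \ref{words}, entered through $c$, with $|w|$ copies of $\C^r$, small links and no return. At its end, $\xi^+$ is a nonzero constant times $(w(a')\otimes c)\xi$.

We now show by downward induction on $t$ that, for every such $c$, finitely many chains of rank $O(r)$ bound $\|(1\otimes c)\xi_t\|$ by $C\|(Q\otimes1)\xi^+\|+C\|\hL\xi\|$.

For a block with a mobile element, write $\beta_t^s$ as a polynomial $p$ in that block. The $t$-th component of $p(a')\xi$ is $\beta_t^s\xi_t$ plus bounded first-leg operators applied to the $\xi_{t'}$, $t'>t$. We conclude by \eqref{krylov} and the induction hypothesis.

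For a constant block, the $t$-th row of the pencil gives
\[
\xi_t=K_t(Y')^{-1}\sum_{j,\ t'>t}(a'_{j,tt'}\otimes Y_j')\xi_{t'}+O(\|\hL\xi\|).
\]
We apply the induction hypothesis to the finitely many maps $c\,\psi Y_j'$, where $\psi$ is an entry of $K_t(Y')^{-1}$.
\end{proof}

\subsection{Adding Kronecker products}
From now on $\B$ is not PI. Write $a_i=\mathsf u_iK(y)^{-1}\mathsf v$ and use the dilation
\[
\hL=\begin{pmatrix}1&\sum_ix_i\mathsf u_i\\ \mathsf v&K(y)\end{pmatrix}.
\]
Fix the data of Proposition \ref{wild}, with $\beta(Y^0)$ invertible. Let $K_1$ be a pencil, containing $K$, which represents $a$, $\chi(\beta)^{-1}$ and the $\phi_l,\phi_l'$.

\begin{pro}\label{kron}
There is an integer $J_0$ with the following property. Let $X',Y'$ be bounded, of sizes $N_1,N_2\le2N$, with $\|K_1(Y')^{-1}\|\le C_1$. Let $T=\sum_{j=1}^4E_j\otimes E_j'$, where the $E_j$ are contractions of rank at most $r_1$ on the first leg, and the $E_j'$ are contractions of rank at most $r_2\le N$ on $V(Y')$. Then there are $X'',Y''$ such that
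\[
|\det\hL(X'',Y'')|\geq e^{-C_2r_1N}\,|\det K(Y')|^{N_1}\,|\det(L(X',Y')-T)|\,|\det\hL(X',Y^0)|^{J_0r_2}.
\]
They differ from $X'\oplus0$ and $Y'\oplus0$ by $O(r_1)$ and $O(r_2)$ respectively in size and rank, and by $O(1)$ in norm. These three constants depend only on $a$, and $C_2$ depends also on $C_1$ and $\|Y'\|$.
\end{pro}
\begin{proof}
Expand the $E_j'$ in matrix units. Proposition \ref{wild} gives
\[
T=\sum_{l=1}^{J_0}B_lC_l\otimes\sigma_l\Psi(\mathsf b_l\mathsf c_l)\sigma_l',
\]
where $B_l,C_l^\star$ are contractions with $r_1$ columns, and $\mathsf b_l,\mathsf c_l^\star$ have $r_2$ columns and norm bounded in terms of $C_1$.

Choose points $Y^l=Y^0+sZ_l$, with generic $Z_l$. If $s_0$ is small, the spectra of the $\beta(Y^l)$ are pairwise disjoint for $|s|=s_0$. Let $\chi_l,\gamma_l,\gamma_l',\Psi_l$ be defined by \eqref{gamma} and \eqref{Psi} at $Y^l$. We also take $s_0$ so small that, for $|s|\le s_0$, $\chi_l(\beta(Y'))$ has bounded inverse and $\chi_l(0)\neq0$. Let $T_s$ be $T$ with $\Psi_l$ in the $l$-th term. It is holomorphic in $s$, and $T_0=T$.

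Fix $s$ with $|s|=s_0$, and set
\[
Y_\epsilon=\begin{pmatrix}Y'&\epsilon b\\ \epsilon c&\bigoplus_lY^l\otimes I_{r_2}\end{pmatrix},
\]
where the $l$-th parts of $b$ and $c$ are $\mathsf b_l$ and $\mathsf c_l$ in their prescribed positions. Let $e_l$ be the spectral idempotent of $\beta(Y_\epsilon)$ near the spectrum of $\beta(Y^l)$. As $\epsilon\to0$ with $N$ fixed, $\beta(Y_\epsilon)$ on the range of $e_l$ is similar to $\beta(Y^l)\otimes I+O(\epsilon^2)$. Hence $\chi_l(\beta)e_l=O(\epsilon^2)$ and
\[
\epsilon^3\big(\epsilon^3+\chi_l(\beta)^2\big)^{-1}=e_l+O(\epsilon)e_l+O(\epsilon^3).
\]
Since $\gamma_l$ and $\gamma_l'$ vanish at $Y^l$, the matrices $\epsilon^{-1}\gamma_le_l$ and $\epsilon^{-1}e_l\gamma_l'$ tend to the off-diagonal blocks $\rho_b$ and $\rho_c'$. Therefore
\begin{equation}\label{resonance}
\epsilon\,\gamma_l\big(\epsilon^3+\chi_l(\beta)^2\big)^{-1}\gamma_l'\longrightarrow\Psi_l(\mathsf b_l\mathsf c_l)\oplus0 .
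\end{equation}

Put $\varpi_l=\epsilon^3+\chi_l(0)^2$. Border $L(X',Y_\epsilon)$, for each $l$, in the following way:
\[
\begin{pmatrix}L&B_l\otimes\epsilon\sigma_l\gamma_l\\ C_l\otimes\gamma_l'\sigma_l'/\varpi_l&I_{r_1}\otimes(\epsilon^3+\chi_l(\beta)^2)/\varpi_l\end{pmatrix}.
\]
The bordered matrix differs from $L(X'\oplus0,Y_\epsilon)$ by a polynomial in $a$ without constant term, whose coefficients have rank $O(r_1)$. By Lemma \ref{words}, its determinant is $\det L(X_\epsilon,Y_\epsilon)$ for some $X_\epsilon$ which is holomorphic in $\epsilon$ near $0$.

Take the Schur complement of the border and use \eqref{resonance}. With $q=O(r_1r_2)$, the coefficient of $\epsilon^q$ in $\det\hL(X_\epsilon,Y_\epsilon)$ is $e^{O(r_1N)}F(s)$ in modulus, where
\[
F(s)=\Big|\det K(Y')^{N_1}\det\big(L(X',Y')-T_s\big)\prod_l\det\hL(X',Y^l)^{r_2}\Big|.
\]
The factor $e^{O(r_1N)}$ comes from the leading coefficients of the $\det(\epsilon^3+\chi_l(\beta)^2)^{r_1}$, from the $\varpi_l$, and from $O(r_1)$ further powers of $\det K$.

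By the maximum principle, $F(s)\geq F(0)$ for some $s$ with $|s|=s_0$. Apply Cauchy's inequality on a circle $|\epsilon|=\epsilon_0$, with $\epsilon_0$ so small that $\epsilon b$ and $\epsilon c$ are contractions. This costs a factor $\epsilon_0^q$ and proves the claim.
\end{proof}

\subsection{End of the proof}
\emph{Choice of parameters.} Fix a small $\delta_2$. Apply Lemma \ref{observe} to $\hL$ and to its transpose, with the legs exchanged, base point $0$ and $\delta=\delta_2$. This requires a generic point $Y^1$. We take it within distance $1$ of $Y^0\otimes I$, with $K_1(Y^1)$ invertible. Apply Lemma \ref{reg} at $Y^1$ to the resulting conditions on the second leg, to $K_1$, and to the matrices $K'$ that Lemma \ref{observe} attaches to the base point $Y^1$ for $\hL$ and its transpose. We get $Y'(w_2)$, and a bound $C_1/2$ for $K_1^{-1}$ at $Y'(w_2)$ and at $Y^1$.

Next fix $\delta_1<\delta_2$, small in terms of $C_1$. Apply Lemma \ref{observe} to $\hL$ and its transpose, with base point $Y^1$ and $\delta=\delta_1$. Choose a generic $X^1$ of norm at most $1$. Apply Lemma \ref{reg} at $X^1$ to all the conditions obtained on the first leg, together with $\hL(x,Y^0)$ and $\hL(x,Y^1)$. We get $X'(w_1)$.

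In both uses of Lemma \ref{reg}, the proportion of new coordinates is as small as we wish. Let $r_1=\lceil C\delta_1N\rceil$ and $r_2=\lceil C\delta_2N\rceil$, with $C$ large and depending only on $\hL$. Put $t=\lim J_0r_2/N$. By subharmonicity, we can fix $w_1,w_2$ on the unit circle so that $X'=X'(w_1)$ and $Y'=Y'(w_2)$ satisfy
\begin{equation}\label{disc}
\sD(\hL(X',Y'))+t\,\sD_1(\hL(X',Y^0))\geq\sD(\hL)-C\delta_2 .
\end{equation}
We may assume that $\hL(X',Y')$ is invertible. If it is not, multiply $X'$ by a scalar tending to $1$ and pass to the limit in the uniform estimates below. Let $R$ be its inverse. Finally, let $j=\lfloor\kappa N^2\rfloor$, where $\kappa\to0$ after all other choices. We write $o(1)$ for this limit.

\emph{Reduction to small rank on both legs.} A box in row $i$ and column $l$ of a Young diagram with $j$ boxes has $\min(i,l)\le\sqrt j$. So Lemma \ref{howe} gives projections $H,H'$ with
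\[
\|\Lambda^j(HRH')\|\geq e^{-o(1)N^2}\|\Lambda^jR\| .
\]
Each of them is dominated by $Q_1\otimes1+1\otimes Q_2$, where $Q_1,Q_2$ are projections of rank $O(\sqrt\kappa N)$ on the two legs.

Attach the four families of chains given by Lemma \ref{observe} for these projections. We get block triangular points $\widetilde X,\widetilde Y$ with $o(1)N$ new coordinates and $\|K_1(\widetilde Y)^{-1}\|\le C_1$. The matrix $\hL(\widetilde X,\widetilde Y)$ is block triangular. All its diagonal blocks other than $\hL(X',Y')$ have bounded inverses. Hence its inverse is
\[
\widetilde R=\iota R\iota'+O(1).
\]
Here $\iota$ is the bounded map which extends a vector so that the new rows of $\hL(\widetilde X,\widetilde Y)$ annihilate it, and $\iota'$ is the transposed construction.

Lemma \ref{observe} gives
\[
\|H\xi\|\le C\|\Pi\iota\xi\|+C\|\hL(X',Y')\xi\|,
\]
where $\Pi$ is a tensor product of projections of ranks at most $2\delta_1N$ and $2\delta_2N$. Thus $H=O_1\Pi\iota+O_2\hL(X',Y')$ with $O_1,O_2$ bounded. There is a transposed formula for $H'$. Together they give
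\[
HRH'=O_1\Pi\widetilde R\,\Pi'O_1'+O(1).
\]
Moreover, at $(\widetilde X,\widetilde Y)$,
\[
\widetilde R=\begin{pmatrix}1\\-K^{-1}\mathsf v\end{pmatrix}L^{-1}\begin{pmatrix}1&-\sum_i\widetilde X_i\mathsf u_iK^{-1}\end{pmatrix}+O(1).
\]
The outer factors are sums of a fixed number of Kronecker products. So there are isometries $q_1,q_1'$ with $r_1$ columns into the first leg, and $q_2,q_2'$ with $r_2$ columns into $V(\widetilde Y)$, such that
\[
Z=(q_1\otimes q_2)^\star L(\widetilde X,\widetilde Y)^{-1}(q_1'\otimes q_2')
\]
satisfies $s_i(HRH')\le C(s_i(Z)+1)$ for all $i$. The constant does not depend on $\kappa$. Consequently
\begin{equation}\label{Z}
\max_i\|\Lambda^iZ\|\geq e^{-o(1)N^2}\|\Lambda^jR\| .
\end{equation}

\emph{The perturbation.} Apply Lemma \ref{four} to $Z$. We have $L(\widetilde X\oplus0_{2r_1},\widetilde Y)=L(\widetilde X,\widetilde Y)\oplus1$. So $gZg'\oplus g''$ is the inverse of this matrix, multiplied on the left by
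\[
\mathcal P=g(q_1\otimes q_2)^\star\oplus g''(1\otimes q_2^\star)
\]
and on the right by
\[
\mathcal P'=(q_1'\otimes q_2')g'\oplus(1\otimes q_2).
\]
The matrix $T=-\mathcal P'(G\otimes1)\mathcal P$ is a sum of four Kronecker products of contractions, of ranks at most $3r_1$ and $r_2$. Lemma \ref{four} gives
\[
|\det(L(\widetilde X\oplus0,\widetilde Y)-T)|\geq e^{-Cr_1r_2}\,|\det L(\widetilde X,\widetilde Y)|\max_i\|\Lambda^iZ\| .
\]

The number $|\det\hL(X',Y')|\,\|\Lambda^jR\|$ is the product of all singular values of $\hL(X',Y')$ but the $j$ smallest. Its logarithm, divided by $N^2$, has a limit at least $\sD(\hL(X',Y'))-o(1)$. Proposition \ref{kron}, \eqref{Z} and \eqref{disc} now provide $X'',Y''$ with
\[
\lim_NN^{-2}\log|\det\hL(X'',Y'')|\geq\sD(\hL)-C\delta_2-C_3\delta_1-o(1),
\]
where $C_3$ depends on $C_1$ but not on $\delta_1$. They are $O(\delta_2)$-modifications, and their norms are bounded independently of the parameters. We choose $\delta_1\le\delta_2/C_3$, take $\kappa$ small, apply Lemma \ref{pad}, and let $\delta_2\to0$. Theorem \ref{det} is proved. \qed

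\section{Random matrices}
\subsection{Two properties of the ensembles}
\begin{lem}\label{typical}
Let $Z$ be a tuple of independent GUE or Haar unitary matrices of size $N$, and let $h\neq0$ have rank degree at most $D$. Let $M$ be the supremum of $\log|h(Z+E)|$ over the tuples $E$ with $\operatorname{rank}E_i\le r$ and $\|E_i\|\le R+\|Z_i\|$. Then
\[
0\le\E\big(M-\log|h(Z)|\big)\le C_RDr\log(eN/r).
\]
\end{lem}
\begin{proof}
Apply Lemma \ref{mahler} conditionally on $Z$. This replaces a unitary letter $U$ by $U(1+WW'^\star)$, and a GUE letter $H$ by $H+GW^\star$ with $G$ Gaussian. We remove these perturbations one at a time.

For a unitary letter, $1+WW'^\star$ has at most $2r$ singular values different from $1$, all at most $2$. By \eqref{jensen}, removing it costs at most $2Dr$.

For a GUE letter, we may assume that $W$ spans the first $r$ coordinates. Write $H=H_0+H_1$, where $H_1$ consists of the first $r$ rows and columns. Let $H_1'$ be an independent copy of $H_1$. As in \cite{CKMYZ}, consider
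\[
\varphi(w)=\E\log|h(H_0+\cos w\,H_1+\sin w\,H_1')| .
\]
It depends only on $\Im w$. The function inside is a Laurent polynomial in $e^{\mathrm iw}$, with exponents between $-2rD$ and $2rD$. So Jensen's formula gives $\varphi(\mathrm iy)\le\varphi(0)+2rD|y|$. When $\sinh y=2^{-1/2}$, the argument of $h$ is distributed as $H$ plus independent complex Gaussians of variance $1/N$ in the first $r$ rows and columns. By subharmonicity, deleting those outside the first $r$ columns does not increase the mean.
\end{proof}

\begin{lem}\label{couple}
Let $m/N\to\delta>0$. Haar unitary matrices $Z_{N+m}$ and $Z_N$ can be coupled so that $Z_{N+m}-Z_N\oplus0$ has rank $O(m)$. The same holds for GUE matrices, with probability tending to one.
\end{lem}
\begin{proof}
A Haar unitary matrix of size $N+m$ is the product of $m$ complex reflections and of $V\oplus I$, with $V$ Haar of size $N$. This proves the first claim.

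For GUE matrices, the semicircle law shows that the eigenvalue counting functions of $Z_{N+m}$ and $Z_N\oplus0$ differ by at most $2m$, with probability tending to one. By the converse of the interlacing theorem, applied $4m$ times, a Hermitian perturbation of rank at most $4m$ changes one spectrum into the other. Conjugate by Haar unitary matrices coupled as above.
\end{proof}

\subsection{Proof of Theorem \ref{main}}
For a unitary letter, the adjoint is the inverse. Linearization and a Schur complement then give a polynomial matrix $L$, without adjoints, such that $|\det L|=|\det(P_N-z)|$ and $\sD(L)=k\log\Delta(P-z)$. Replace each unitary letter $U$ by $U-I$. Then $L(0,0)$ is invertible unless $z$ is an eigenvalue of the $k\times k$ matrix obtained by setting the unitary letters to $1$ and the others to $0$. We exclude these values of $z$.

By asymptotic freeness \cite{Voi}, each leg converges in $\star$-distribution, in probability, together with all its blocks. The limit is admissible. Indeed, take a polynomial matrix in the blocks which is invertible at some pair of points. Apply Lemma \ref{typical} with $r=N$, and compare with direct sums of these points. The mean log-determinant is at least $-CN^2$ along suitable $N$, and $\sD$ dominates its normalized limit.

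Regularizing the determinant shows that $N^{-2}\log|\det L|\le\sD(L)+\varepsilon$ with probability tending to one. Suppose that, for infinitely many sizes $N'$, the event
\[
N'^{-2}\log|\det L|<\sD(L)-\varepsilon
\]
has probability at least $\varepsilon$. Fix a small $\delta$, and write $N'=N+m$ with $m/N\to\delta$. By Lemmas \ref{typical} and \ref{couple} and Markov's inequality, we can choose realizations in this event with the following properties.
\begin{itemize}
\item No perturbation of rank $C\delta N$ and norm at most $C$ increases $\log|\det L|$ by more than $\varepsilon N'^2/2$.
\item They are within rank $O(m)$ of $X_N\oplus0$ and $Y_N\oplus0$, where $X_N$ and $Y_N$ are bounded and converge, with all their blocks, to the limit above.
\end{itemize}
Theorem \ref{det} and \eqref{Sdelta} give realizations of $(X^\delta,Y^\delta)$ at which $N^{-2}\log|\det L|$ has limit at least $\sD(L)-C\delta\log(1/\delta)$. They are within rank $O(m)$ of our tuples. For small $\delta$, this is a contradiction.

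The logarithmic potentials thus converge in probability for almost every $z$, and the norms are bounded with probability tending to one. The eigenvalue distributions therefore converge \cite[Section 2.8]{Tao}. \qed

\subsection{Proof of Theorem \ref{open}}
Theorem \ref{det} makes no assumption on the joint law of the two legs. Admissibility depends only on their separate limits, so it can be checked with independent copies. The one new point is that the two legs are modified independently, which breaks the constraint defining the model. We restore it by a block triangular extension of relative size $O(\delta)$. The contradiction argument above then applies, with $O(m)$ more coordinates in Lemma \ref{couple}.

\emph{Channels.} Take $z\notin\{0,1\}$, the legs $(U_i)$ and $(\overline{U_i})$, and $L=\sum x_i\otimes y_i-z$. The two legs have the same law. Every tuple is the first block column of some matrix, so admissibility follows as before.

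For an invertible matrix $U$ of size $dN'$, let $A=(A_i)$ be its first block column, and $B=(B_i)$ the first block row of $U^{-1}$. Set
\[
h(U)=(\det U)^{N'}\det\Big(\sum_iA_i\otimes B_i^{\mathsf T}-z\Big).
\]
By a Schur complement, $h$ is the determinant of a matrix which is affine in $U$, and its rank degree is at most $2N'$. On unitary matrices, $|h|=|\det L|$. We apply Lemma \ref{typical} to $h$.

Let $(A_i)$ and $(B_i^{\mathsf T})$ be the modified legs given by Theorem \ref{det}. Then $I-\sum B_iA_i=EF$, where $E$ and $F^\star$ are bounded and have $m'=O(m)$ columns. For $|\theta|=1$, set
\[
A_1'=A_1\oplus\theta I,\quad B_1'=B_1\oplus\theta^{-1}I,\quad A_2'=\begin{pmatrix}A_2&0\\F&0\end{pmatrix},\quad B_2'=\begin{pmatrix}B_2&E\\0&0\end{pmatrix},
\]
and extend the other matrices by zero. Then $\sum B_i'A_i'=I$. Both tuples are block triangular, so $\det L$ is multiplied by
\[
\det(\theta B_1-z)^{m'}\det(\theta^{-1}A_1-z)^{m'}(1-z)^{m'^2}.
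\]
By Jensen's formula, this factor has modulus at least $e^{-C\delta N^2}$ for some $\theta$.

Let $(W,W_\perp)$ be the sampled unitary matrix, with $W$ its first block column. The spaces $\ker B'$ and $\ker W^\star$ have the same dimension, and they share a subspace of codimension $O(m)$. Choose an isometry $W_\perp'$ onto $\ker B'$ which differs from $W_\perp$ by rank $O(m)$. The matrix $U'=(A',W_\perp')$ is bounded, and its inverse has block rows $B'$ and $W_\perp'^\star(1-A'B')$. So this inverse is bounded too, and $|\det U'|\geq e^{-Cm}$. Thus $U'$ is a perturbation of rank $O(m)$ of the sample, with $\log|h(U')|\geq(\sD(L)-C\delta\log(1/\delta))N^2$. This is the required contradiction.

\emph{Lindblad generators.} Write each $G_i$ in terms of two GUE matrices. When these take complex values, the pair $(G_i,G_i^\star)$ becomes an arbitrary pair $(A_i,B_i)$, and $H$ becomes an arbitrary matrix. The generator becomes
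\[
\xi\mapsto\sum_{i\geq1}A_i\xi B_i+A_0\xi+\xi B_0,
\]
where $A_0=-\mathrm i\alpha H-\frac12\sum B_iA_i$ and $B_0=\mathrm i\alpha H-\frac12\sum B_iA_i$. Since $\alpha\neq0$, the only constraint is
\[
A_0+B_0+\sum_{i\geq1}B_iA_i=0 .
\]
Take $z\neq0$, and the legs $(A_i)_{i\geq0}$ and $(B_i^{\mathsf T})_{i\geq0}$. They have the same law. Each leg can take arbitrary values, which gives admissibility.

After independent modifications, the left side of the constraint is $-EF$, with $E$ and $F$ as above. Extend $A_1$ by $F$ and $B_1$ by $E$, as we did for $A_2$ and $B_2$. Replace $A_0,B_0$ by $A_0\oplus\theta I$ and $B_0\oplus(-\theta I)$, and extend the other matrices by zero. The constraint is restored, and the determinant is multiplied by
\[
\det(B_0+\theta-z)^{m'}\det(A_0-\theta-z)^{m'}(-z)^{m'^2}.
\]
This factor again has modulus at least $e^{-C\delta N^2}$ for some $|\theta|=1$. The corresponding complex values of the GUE letters are bounded and within rank $O(m)$ of the sample. Lemma \ref{typical} gives the contradiction. \qed

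\begin{rem}
Three cases are not covered. The first is that of three or more legs, where Lemma \ref{howe} is not available. The second is that of a general polynomial with the same GUE matrices on both legs. The third is the unitary Brownian motion at a finite time, for which we have not proved Lemma \ref{typical}. We also do not compute the limiting measures.
\end{rem}

\begin{thebibliography}{99}
\bibitem{Ami} S. A. Amitsur, Rational identities and applications to algebra and geometry, J. Algebra 3 (1966).
\bibitem{BC} S. Belinschi, M. Capitaine, Strong convergence of tensor products of independent G.U.E. matrices, arXiv:2205.07695.
\bibitem{BoCo} C. Bordenave, B. Collins, Norm of matrix-valued polynomials in random unitaries and permutations, arXiv:2304.05714.
\bibitem{BCKP} T. Brailovskaya, N. Cook, T. Kemp, F. Parraud, Eigenvalues of Brownian motions on $GL(N,\C)$, arXiv:2511.10535.
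\bibitem{Brown} L. G. Brown, Lidskii's theorem in the type II case, in Geometric Methods in Operator Algebras (Kyoto, 1983), Longman, 1986.
\bibitem{BCSZ} W. Bruzda, V. Cappellini, H.-J. Sommers, K. \.Zyczkowski, Random quantum operations, Phys. Lett. A 373 (2009).
\bibitem{Cohn} P. M. Cohn, Free Ideal Rings and Localization in General Rings, Cambridge University Press, 2006.
\bibitem{CKMYZ} B. Collins, Y. Kitagawa, A. Miyagawa, W. Yuan, P. Zhong, Brown measures and spectral convergence for arbitrary GUE polynomials, arXiv:2611.12785.
\bibitem{CGH} N. Cook, A. Guionnet, J. Husson, Spectrum and pseudospectrum for quadratic polynomials in Ginibre matrices, Ann. Inst. Henri Poincar\'e Probab. Stat. 58 (2022).
\bibitem{DH} N. Demni, T. Hamdi, Support of the Brown measure of the product of a free unitary Brownian motion by a free self-adjoint projection, arXiv:2002.04585.
\bibitem{DLTCZ} S. Denisov, T. Laptyeva, W. Tarnowski, D. Chru\'sci\'nski, K. \.Zyczkowski, Universal spectra of random Lindblad operators, Phys. Rev. Lett. 123 (2019).
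\bibitem{DM} H. Derksen, V. Makam, Polynomial degree bounds for matrix semi-invariants, Adv. Math. 310 (2017).
\bibitem{DHK} B. Driver, B. Hall, T. Kemp, The Brown measure of the free multiplicative Brownian motion, Probab. Theory Related Fields 184 (2022).
\bibitem{HL} U. Haagerup, F. Larsen, Brown's spectral distribution measure for $R$-diagonal elements in finite von Neumann algebras, J. Funct. Anal. 176 (2000).
\bibitem{HS1} U. Haagerup, H. Schultz, Brown measures of unbounded operators affiliated with a finite von Neumann algebra, Math. Scand. 100 (2007).
\bibitem{HS2} U. Haagerup, H. Schultz, Invariant subspaces for operators in a general II$_1$-factor, Publ. Math. IH\'ES 109 (2009).
\bibitem{Han} Y. Han, Brown measure convergence for the spectrum of polynomials in Ginibre matrices, arXiv:2606.01664.
\bibitem{Han2} Y. Han, Universality of Brown measure convergence for non-Gaussian matrix polynomials with adjoints, arXiv:2611.20657.
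\bibitem{HKV} J. W. Helton, I. Klep, J. Vol\v ci\v c, Geometry of free loci and factorization of noncommutative polynomials, Adv. Math. 331 (2018).
\bibitem{HKPV} J. B. Hough, M. Krishnapur, Y. Peres, B. Vir\'ag, Determinantal processes and independence, Probab. Surv. 3 (2006).
\bibitem{Howe} R. Howe, Perspectives on invariant theory, in The Schur Lectures (1992), Israel Math. Conf. Proc. 8, 1995.
\bibitem{KVV} D. Kaliuzhnyi-Verbovetskyi, V. Vinnikov, Noncommutative rational functions, their difference-differential calculus and realizations, Multidimens. Syst. Signal Process. 23 (2012).
\bibitem{LSY} C. Lancien, P. Oliveira Santos, P. Youssef, Limiting spectral distribution of random self-adjoint quantum channels, arXiv:2311.12368.
\bibitem{Row} L. H. Rowen, Polynomial Identities in Ring Theory, Academic Press, 1980.
\bibitem{SRCP} L. S\'a, P. Ribeiro, T. Can, T. Prosen, Spectral transitions and universal steady states in random Kraus maps and circuits, arXiv:2007.04326.
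\bibitem{SRP} L. S\'a, P. Ribeiro, T. Prosen, Spectral and steady-state properties of random Liouvillians, arXiv:1905.02155.
\bibitem{Sch} H. Schultz, Brown measures of sets of commuting operators in a type II$_1$ factor, J. Funct. Anal. 236 (2006).
\bibitem{Sni} P. \'Sniady, Random regularization of Brown spectral measure, J. Funct. Anal. 193 (2002).
\bibitem{Tao} T. Tao, Topics in Random Matrix Theory, American Mathematical Society, 2012.
\bibitem{Voi} D. Voiculescu, Limit laws for random matrices and free products, Invent. Math. 104 (1991).
\end{thebibliography}

\end{document}
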